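\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ls}{\lesssim}
\newcommand{\wE}{\widetilde E}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Isometric embeddings with optimal Sobolev and H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
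\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
{\bf Abstract:} Let $g$ be a continuous Riemannian metric on a smooth manifold of dimension $n\ge2$. We first construct approximate solutions of the Gauss equation which depend on the data continuously for weak topologies. From this and a compactness argument we deduce that, for $n<q<\infty$, the metric $g$ is induced by a $W^{2,q}_{\loc}$ embedding into a Euclidean space if and only if $g\in W^{1,q}_{\loc}$ and its curvature is in $L^{q/2}_{\loc}$. We also characterize the metrics induced by $C^{1,\alpha}$ embeddings. In particular, every $C^\beta$ metric with $0<\beta<2$ has an isometric embedding of class $C^{1,\beta/2}$. This is the borderline case left open by K\"all\'en's theorem of 1978.
\end{minipage}
\end{center}

\section{Introduction and Statement of Main Results}\label{s1}

Let $M$ be a smooth manifold without boundary, of dimension $n\ge2$, and let $g$ be a continuous Riemannian metric on $M$. A $C^1$ embedding $u:M\to\R^N$ is isometric if $Q(u)=g$, where in local coordinates
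$$Q(u)_{ij}:=\partial_iu\cdot\partial_ju .$$
Nash proved that such an embedding exists when $N$ is large \cite{n54}, and that it can be taken of class $C^k$ if $g$ is of class $C^k$ with $3\le k\le\infty$ \cite{n56}. Jacobowitz \cite{j} extended the second result to H\"older classes of order greater than $2$, and G\"unther \cite{g} reduced its perturbative part to the contraction principle.

For metrics with at most two derivatives the picture is different. K\"all\'en \cite{k} showed that a $C^\beta$ metric on a compact manifold, $0<\beta\le 2$, has an isometric embedding of class $C^{1,\alpha}$ for each $\alpha<\beta/2$, and that in general there is none for $\alpha>\beta/2$. His theorem does not decide the case $\alpha=\beta/2$. Recent work by convex integration has lowered the codimension, down to immersions of planar domains into $\R^4$ \cite{le}, but it keeps the strict inequality.

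Less is known about embeddings with a second fundamental form. Isometric immersions of Sobolev class have been studied for their rigidity and for the validity of the Gauss equation \cite{cl,nn}, and $W^{2,q}$ immersions into $\R^3$ have been constructed for some negatively curved surfaces \cite{li}. Kapovitch and Lytchak \cite{kl} asked whether manifolds with two-sided curvature bounds embed isometrically in the class $C^{1,1}$. Cheng \cite{ch} found complete manifolds of bounded curvature with no isometric immersion of bounded mean curvature. We know of no earlier theorem which provides an isometric embedding with weak second derivatives for every $C^2$ metric, even locally.

In this paper we determine exactly which metrics are induced by embeddings of class $W^{2,q}$, $n<q<\infty$, and of class $C^{1,\alpha}$, $0<\alpha<1$.

Our approach has a parallel in the theory of compact commutators. Uchiyama \cite{u78}, and Duong, Li, Mao, Wu and Yang \cite{dlmwy} in the Bessel setting, proved that the commutator of a BMO function $b$ with a Riesz transform is compact exactly when $b\in{\rm CMO}$. Their argument has two parts. One is compactness for smooth symbols. The other is a lower bound, obtained by testing the commutator far from the interval on which $b$ oscillates, where a main term dominates all errors. The curvature of $Q(u)$, integrated against $b$, is to leading order the quadratic form of such a commutator; see Remark \ref{r-comm}. The first part then corresponds to the weak continuity of the Gauss equation, and the second, in dual form, to its approximate solvability. We combine these two properties, both proved below, into exact solvability.

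To state the results we need the linear part of the curvature.

\begin{defn}\label{d-S}
For a symmetric $2$-tensor $\tau$ on an open subset of $\R^n$, with distributional entries, let
$$(\cS\tau)_{ijkl}:=\partial_i\partial_l\tau_{jk}+\partial_j\partial_k\tau_{il}-\partial_i\partial_k\tau_{jl}-\partial_j\partial_l\tau_{ik}.$$
If $g\in W^{1,q}_\loc$ with $q>n$, its \emph{curvature} is the distribution given by the classical formula
$${\rm Riem}_{ijkl}:=\tfrac12(\cS g)_{ijkl}+\sum_{a,b}g_{ab}\big(\Gamma^a_{il}\Gamma^b_{jk}-\Gamma^a_{ik}\Gamma^b_{jl}\big).$$
\end{defn}

The Christoffel symbols lie in $L^q_\loc$, so ${\rm Riem}\in L^{q/2}_\loc$ if and only if $\cS g\in L^{q/2}_\loc$. We write $C^s_*$, $s\in\R$, for the H\"older--Zygmund spaces, which are recalled in Section \ref{s2}. Local conditions on $M$ are required in every chart. In the following statements $N$ is an integer depending only on $n$.

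\begin{thm}\label{t-sob}
Let $n<q<\infty$. Then $(M,g)$ has an isometric embedding in $W^{2,q}_\loc(M;\R^N)$ if and only if $g\in W^{1,q}_\loc$ and ${\rm Riem}\in L^{q/2}_\loc$.
\end{thm}

\begin{thm}\label{t-hol}
Let $0<\alpha<1$. Then $(M,g)$ has an isometric embedding in $C^{1,\alpha}_\loc(M;\R^N)$ if and only if $g\in C^{\alpha}_\loc$ and $\cS g\in C^{2\alpha-2}_{*,\loc}$.
\end{thm}

The conditions are necessary for embeddings into a Euclidean space of any dimension.

\begin{cor}\label{c-main}
{\rm(i)} Every metric of class $C^\beta_{*,\loc}$, $0<\beta<2$, has an isometric embedding of class $C^{1,\beta/2}_\loc$ into $\R^N$. For instance, Lipschitz metrics embed in the class $C^{1,1/2}_\loc$.

{\rm(ii)} Every metric of class $W^{2,p}_\loc$, $n/2<p<\infty$, has an isometric embedding of class $W^{2,2p}_\loc$ into $\R^N$.

The exponents $\beta/2$ and $2p$ cannot be increased.
\end{cor}

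Part (ii) applies, for each finite $p$, to $C^2$ and $C^{1,1}$ metrics. It also applies to manifolds with two-sided curvature bounds in the sense of Alexandrov. Indeed, by Nikolaev's theorem \cite{bn}, their harmonic charts form a $C^3$ atlas in which the metric is in $W^{2,p}_\loc$ for all finite $p$. Our embedding depends on $p$, and the results do not cover $q=\infty$, which is the case asked about in \cite{kl}, or $q\le n$. We obtain $N=O(n^4)$ and have not tried to lower it.

The proofs occupy Sections \ref{s2}--\ref{s5} and rest on four points.

(i) A decomposition of symmetric tensors (Lemma \ref{l-dec}), which is a form of G\"unther's trick \cite{g}. It reduces the problem to prescribing $\cS Q(u)$.

(ii) An approximate factorization (Theorem \ref{t-fac}). For a tensor $h$ we construct a map $V(h)$ with $\cS Q(V(h))$ close to $\cS h$. This is the main step. In the Sobolev case we split $h$ according to the size of its second derivatives, and pair each piece with a Nash spiral whose wavelength adapts to the piece and whose support is much longer in $n-1$ directions. Approximate factorization as the dual of a commutator lower bound goes back to Uchiyama \cite{u81}; see also Hyt\"onen \cite{hy}.

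(iii) A perturbation theorem (Theorem \ref{t-pert}). Iterating an approximate factorization in the usual way would need infinitely many coordinates. We instead make $V$ weakly continuous and remove the error with Schauder's fixed point theorem. A compactness argument of this type was used by H\"ormander \cite{ho} for the Nash--Moser theorem.

(iv) A standard gluing argument, which passes from tori to general manifolds (Section \ref{s5}).

We point out why G\"unther's method alone is not enough. It corrects an error $h$ by a map which is no more regular than $h$. A correction in $W^{2,q}$ creates a new error which is only in $W^{2,q/2}$, so the iteration does not close. The spirals in (ii) are strongly curved exactly where $h$ is rough, and this restores the lost integrability.

Throughout, $A\ls B$ means $A\le CB$ with $C$ depending only on $n$ and on the exponent $p$ or $\alpha$. We identify $\C^k$ with $\R^{2k}$ and use a dot for the real inner product. Standard basis vectors are written $\be_i$, and $\T^n:=\R^n/2\pi\Z^n$. Functions on $\T^n$ are also regarded as periodic functions on $\R^n$, and $|E|$ is the measure of $E\subset\T^n$.

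\section{Preliminaries: The Gauss equation and a decomposition of tensors}\label{s2}

This section fixes the function spaces and collects the properties of $Q$ and $\cS$ used later.

Fix a real even function $\varphi\in C_c^\infty(\{|\eta|<2\})$ which equals $1$ for $|\eta|\le1$. Let $P_0:=\varphi(D)$ and $P_k:=\varphi(2^{-k}D)-\varphi(2^{1-k}D)$ for $k\ge1$. The space $C^s_*(\R^n)$ has the norm $\sup_k2^{ks}\|P_kf\|_\infty$. We use the following standard facts; see \cite[Chapter 2]{bcd}. For nonintegral $s>0$, $C^s_*$ is the usual H\"older space, and $C^1_*$ contains the bounded Lipschitz functions. Multiplication by a test function preserves $C^s_*$, a derivative maps $C^s_*$ to $C^{s-1}_*$, and $G:=(1-\Delta)^{-1}$ maps $C^s_*$ to $C^{s+2}_*$. Finally, if $s>0$ and $\widehat{f_k}$ is supported in $\{|\eta|\le2^{k+3}\}$, then
\begin{equation}\label{e-series}
\Big\|\sum_{k\ge0}f_k\Big\|_{C^s_*}\le C(n,s)\sup_k2^{ks}\|f_k\|_\infty .
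\end{equation}

We treat two settings together.

{\bf (S)} Here $n/2<p<\infty$, functions are defined on $\T^n$, and
$$Y:=W^{2,2p},\qquad Y_-:=W^{1,2p},\qquad X:=W^{2,p},\qquad X_-:=L^p .$$

{\bf (H)} Here $0<\alpha<1$, functions are $2\pi m\Z^n$-periodic for some integer $m\ge1$, norms are taken on $\R^n$, and
$$Y:=C_*^{1+\alpha},\qquad Y_-:=C_*^{\alpha},\qquad X:=C_*^{2\alpha},\qquad X_-:=C_*^{2\alpha-2}.$$
All constants will be independent of $m$.

In both settings $X\subset Y_-$, the space $Y_-$ is an algebra, a derivative maps $Y_-$ to $X_-$, and $G$ maps $X_-$ to $X$. By the Sobolev embedding and the Arzel\`a--Ascoli theorem, closed balls of $X$ are compact in $C^0$, and closed balls of $Y$ are compact in $C^1$. Let $\cE$ be the space of symmetric tensors with finite norm
$$\|\tau\|_\cE:=\|\tau\|_{Y_-}+\|\cS\tau\|_{X_-}.$$

For vector-valued maps $v,v'$ and a $1$-form $w$, put
$$Q(v,v')_{ij}:=\tfrac12(\partial_iv\cdot\partial_jv'+\partial_jv\cdot\partial_iv'),\qquad(\cL w)_{ij}:=\partial_iw_j+\partial_jw_i .$$
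Direct computation gives $\cS\cL=0$ and $2Q(v,v')=\cL(v\cdot\nabla v')-2v\cdot D^2v'$. Hence
\begin{equation}\label{e-parts}
\cS Q(v,v')=-\cS(v\cdot D^2v').
\end{equation}
When $\cS Q(v)$ is expanded the third derivatives cancel, and we obtain the Gauss equation in the form
\begin{equation}\label{e-gauss}
(\cS Q(v))_{ijkl}=2\big(\partial_i\partial_kv\cdot\partial_j\partial_lv-\partial_i\partial_lv\cdot\partial_j\partial_kv\big).
\end{equation}
By approximation these identities hold for $v,v'\in W^{2,2}_\loc$. Polarizing \eqref{e-gauss}, we get
\begin{equation}\label{e-point}
|\cS Q(v,v')|\ls|D^2v|\,|D^2v'|\quad\text{a.e.}
\end{equation}

In setting (H) the following variant of the quadratic estimate in \cite{cds} replaces \eqref{e-point}. Call a sequence of maps $(v_k)_{k\ge0}$ \emph{$B$-admissible} if $\widehat{v_k}$ is supported in $\{|\eta|\le2^{k+2}\}$ and $\|v_k\|_\infty\le B2^{-k(1+\alpha)}$. By \eqref{e-series}, such a sequence satisfies $\|\sum_kv_k\|_Y\ls B$.

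\begin{lem}\label{l-gap}
In setting {\rm(H)}, let $(v_k)$ be $B$-admissible and $(v'_l)$ be $B'$-admissible. Let $\kappa\ge0$, and let $\mathcal I$ be a set of pairs $(k,l)$ with $|k-l|\ge\kappa$. Then
$$\Big\|\cS\sum_{(k,l)\in\mathcal I}Q(v_k,v_l')\Big\|_{X_-}\ls BB'2^{-\kappa(1-\alpha)}.$$
\end{lem}

\begin{proof}
By Bernstein's inequality the series converges absolutely and uniformly. By symmetry we may assume that $l\le k-\kappa$ on $\mathcal I$. By \eqref{e-parts}, the expression to be estimated is $-\cS\sum_kf_k$, where $f_k:=\sum_{l:(k,l)\in\mathcal I}v_k\cdot D^2v'_l$. The spectrum of $f_k$ lies in $\{|\eta|\le2^{k+3}\}$, and
$$\|f_k\|_\infty\ls BB'2^{-k(1+\alpha)}\sum_{l\le k-\kappa}2^{l(1-\alpha)}\ls BB'2^{-\kappa(1-\alpha)}2^{-2\alpha k}.$$
It remains to use \eqref{e-series} with $s=2\alpha$ and the boundedness of $\cS:X\to X_-$.
\end{proof}

\begin{lem}\label{l-Q}
In both settings, $\|Q(v)\|_\cE\ls\|v\|_Y^2$. If $(v_\nu)$ is bounded in $Y$ and tends to $v$ in distributions, then $v_\nu\to v$ in $C^1$, $Q(v_\nu)\to Q(v)$ uniformly, and $\cS Q(v_\nu)\to\cS Q(v)$ in distributions.
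\end{lem}

\begin{proof}
The bound for $\|Q(v)\|_{Y_-}$ holds because $Y_-$ is an algebra. The bound for $\|\cS Q(v)\|_{X_-}$ follows from \eqref{e-point} in setting (S), and from Lemma \ref{l-gap} with $v_k=v_k'=P_kv$ and $\kappa=0$ in setting (H). The second assertion follows from the compactness of balls of $Y$ in $C^1$.
\end{proof}

\begin{rem}\label{r-comm}
Let $R_i:=\partial_i(-\Delta)^{-1/2}$ be the Riesz transforms. For $v\in C_c^\infty(\R^n)$ put $F_k:=(-\Delta)^{1/2}\partial_kv$, so that $\partial_i\partial_kv=R_iF_k$. Since $R_i^*=-R_i$, formula \eqref{e-gauss} gives
$$\frac12\int b\,(\cS Q(v))_{ijkl}\,dx=\int F_l\,\big([b,R_j]R_iF_k-[b,R_i]R_jF_k\big)\,dx .$$
Thus the weak continuity of $\cS Q$ in Lemma \ref{l-Q} expresses the compactness of commutators with smooth symbols. In our range of exponents it has the short proof given above. The link between commutators and determinants is due to Coifman, Lions, Meyer and Semmes \cite{clms}. Lindberg \cite{lin} used compact commutators to study the range of the Jacobian.
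\end{rem}

Let $\Xi:=\{\be_i\}_{i\le n}\cup\{\be_i+\be_j\}_{i<j\le n}$. The matrices $\xi\otimes\xi$, $\xi\in\Xi$, form a basis of the symmetric matrices. Put
$$u_0(x):=(e^{\ii\xi\cdot x})_{\xi\in\Xi}\in\C^\Xi=\R^{n(n+1)} .$$
The tensor $Q(u_0)=\sum_\xi\xi\otimes\xi$ is constant.

\begin{lem}\label{l-dec}
There are linear operators $H$ and $Z$, continuous on periodic distributions, and a constant $C_1$ such that every $\tau\in\cE$ satisfies
$$\tau=H\tau+2Q(u_0,Z\tau),\qquad\|H\tau\|_X\le C_1\|\cS\tau\|_{X_-},\qquad\|Z\tau\|_Y\le C_1\|\tau\|_{Y_-}.$$
\end{lem}

\begin{proof}
Put $w_k:=\sum_j(\partial_j\tau_{jk}-\frac12\partial_k\tau_{jj})$. Then $\sum_j(\cS\tau)_{ijkj}=(\cL w)_{ik}-\Delta\tau_{ik}$. Setting $(H\tau)_{ik}:=G\sum_j(\cS\tau)_{ijkj}$, we obtain
$$\tau=H\tau+G\tau-\cL Gw .$$
The bound for $H$ is clear, and $\|G\tau\|_Y+\|Gw\|_Y\ls\|\tau\|_{Y_-}$. If $z=((a_\xi+\ii b_\xi)e^{\ii\xi\cdot x})_{\xi\in\Xi}$ with real functions $a_\xi,b_\xi$, then
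$$2Q(u_0,z)=2\sum_\xi a_\xi\,\xi\otimes\xi+\cL\Big(\sum_\xi b_\xi\,\xi\Big).$$
Define $a_\xi$ by $2\sum_\xi a_\xi\,\xi\otimes\xi=G\tau$. Take $b_{\be_k}:=-Gw_k$, and $b_\xi:=0$ for the other $\xi$. Then $Z\tau:=z$ has the required properties.
\end{proof}

\section{A weakly continuous approximate factorization}\label{s3}

Let $\mathcal B$ be the closed unit ball of the space of symmetric tensors with entries in $X$, and let $N_1:=16n^2(n+1)$. This section is devoted to the following theorem.

\begin{thm}\label{t-fac}
In both settings, for every $\epsilon>0$ there are a constant $C_\epsilon$ and a map $V$, which assigns to $h\in\mathcal B$ an $\R^{N_1}$-valued function $V(h)\in Y$, such that
\begin{itemize}
\item[\rm(a)] $\|V(h)\|_Y\le C_\epsilon$;
\item[\rm(b)] $\|\cS(Q(V(h))-h)\|_{X_-}\le\epsilon$;
\item[\rm(c)] if $h_\nu\to h$ uniformly within $\mathcal B$, then $V(h_\nu)\to V(h)$ in $C^1$.
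\end{itemize}
\end{thm}

Setting (S) requires two lemmas. The first provides a truncation of second derivatives which, unlike one based on Whitney cubes, depends continuously on the function. The operator is a mixed compensated convex transform in the sense of Zhang \cite{z}; see also Bernard \cite{be}. The pointwise Taylor estimate in the proof goes back to Calder\'on and Zygmund \cite{cz}.

\begin{lem}\label{l-trunc}
There are maps $T_\lambda:C(\T^n)\to C^{1,1}(\T^n)$, $\lambda>0$, such that
\begin{itemize}
\item[\rm(i)] $T_\lambda0=0$, $\|T_\lambda a-T_\lambda a'\|_\infty\le\|a-a'\|_\infty$, and $T_\lambda a\to a$ uniformly as $\lambda\to\infty$;
\item[\rm(ii)] $\nabla T_\lambda a$ is $2\lambda$-Lipschitz;
\item[\rm(iii)] if $a\in W^{2,p}$ with $n/2<p<\infty$, there is a function $\Theta$ with $\|\Theta\|_p\ls\|D^2a\|_p$ and $\{T_\lambda a\ne a\}\subset\{\Theta>\lambda\}$ for all $\lambda>0$.
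\end{itemize}
\end{lem}

\begin{proof}
Let $T^-_\lambda a$ be the supremum of all functions $\ell(x)-\lambda|x|^2$, with $\ell$ affine, which lie below $a$ on $\R^n$. Thus $T_\lambda^-a+\lambda|x|^2$ is the convex envelope of $a+\lambda|x|^2$. Put $T^+_\lambda a:=-T^-_\lambda(-a)$ and $T_\lambda:=T^-_\lambda T^+_\lambda$. These operators preserve order, fix $0$, and commute with translations and with the addition of constants. Hence they preserve periodicity, and the first two claims in (i) hold.

Let $F:=T^+_\lambda a+\lambda|x|^2$, and let $\Phi=T_\lambda a+\lambda|x|^2$ be its convex envelope. Since $F-2\lambda|x|^2$ is concave, for all $x,y$ we have
$$\tfrac12[\Phi(x+y)+\Phi(x-y)]-2\lambda|y|^2\le\tfrac12[F(x+y)+F(x-y)]-2\lambda|y|^2\le F(x).$$
The left-hand side is convex in $x$, so it is at most $\Phi(x)$. Therefore $0\le D^2\Phi\le4\lambda I$ in distributions, which gives (ii).

Suppose now that, for some point $x$ and some affine $\ell$,
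\begin{equation}\label{e-touch}
|a(y)-\ell(y)|\le\lambda|y-x|^2\quad\text{for all }y\in\R^n .
\end{equation}
Then $T_\lambda^+a$, and in turn $T_\lambda a$, lie between the two paraboloids $\ell\pm\lambda|\cdot-x|^2$. Hence $T_\lambda a(x)=a(x)$. In particular $T_\lambda$ fixes any given $C^2$ function when $\lambda$ is large, and the last claim in (i) follows by density.

For (iii), fix $s\in(n/2,p)$ and put $\Theta_0:=(\mathcal M|D^2a|^s)^{1/s}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Then $\|\Theta_0\|_p\ls\|D^2a\|_p$. Let $\Theta_0(x)<\infty$. By the Sobolev--Poincar\'e inequality, for each $r\in2^\Z$ there is an affine $\ell_r$ with $|a-\ell_r|\ls r^2\Theta_0(x)$ on $B(x,r)$. It follows that
$$|(\ell_r-\ell_{r/2})(x)|+r|\nabla(\ell_r-\ell_{r/2})|\ls r^2\Theta_0(x).$$
So $\ell_r$ tends to an affine function $\ell$ as $r\to0$, and $|a-\ell|\ls r^2\Theta_0(x)$ on $B(x,r)$ for all $r$. Thus \eqref{e-touch} holds whenever $\lambda\ge C\Theta_0(x)$, and we take $\Theta:=C\Theta_0$.
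\end{proof}

The second lemma factorizes a single piece with bounded second derivatives. Its point is that the gain $K^{-2}$ in \eqref{e-psi} outweighs, in $L^p$, the loss $K^{n-1}$ in \eqref{e-meas}.

\begin{lem}\label{l-one}
Let $K\ge1$. Let $b\in C^{1,1}(\T^n)$ be such that $\|b\|_\infty\le1$ and $\nabla b$ is $1$-Lipschitz, and put $E:=\{b\ne0\}$. There are an open set $\wE\supset E$ and maps $\psi,\phi\in C^{1,1}(\T^n;\C^2)$ such that
\begin{equation}\label{e-meas}
|\wE|\ls K^{n-1}|E|
\end{equation}
and, almost everywhere,
\begin{align}
&|D^i\psi|\ls\one_{\wE},\qquad|D^i\phi|\ls\one_E\qquad(i=0,1,2),\label{e-size}\\
&|\cS Q(\psi)|\ls K^{-2}\one_{\wE},\label{e-psi}\\
&|\cS(2Q(\phi,\psi)-b\,\be_1\otimes\be_1)|\ls K^{-1}\one_E .\label{e-mixed}
\end{align}
For fixed $K$, the map $b\mapsto(\psi,\phi)$ is continuous for uniform convergence.
\end{lem}

\begin{proof}
{\bf Step I} (The wavelength). Write $x=(x_1,x')$ and $|x|_K:=|(x_1,x'/K)|$, so that $|x|_K\le|x|$. Denote the open balls of this norm by $B_K$. Define
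$$\delta(x):=\sup_{y\in\R^n}\big(|b(y)|^{1/2}-|x-y|_K\big),\qquad\wE:=\{\delta>0\}=\bigcup_{y\in E}B_K\big(y,|b(y)|^{1/2}\big).$$
The function $\delta$ is periodic and $1$-Lipschitz for $|\cdot|_K$, and $|b|^{1/2}\le\delta\le1$. If $|y-x|=t$, then $|b(y)|\le(\delta(x)+t)^2$. Taylor's formula therefore gives
$$t|\nabla b(x)|\le(\delta(x)+t)^2+\delta(x)^2+t^2/2 .$$
Taking $t=\delta(x)$, we obtain
\begin{equation}\label{e-b}
|D^ib|\ls\delta^{2-i}\quad\text{on }\wE\qquad(i=0,1,2).
\end{equation}

Let $y\in E$ and $r:=|b(y)|^{1/2}$. On the half of the Euclidean ball $B(y,r)$ where $b(y)\nabla b(y)\cdot(x-y)\ge0$ we have $|b(x)|\ge r^2/2$. Hence $E$ fills a fraction at least $\frac12K^{1-n}$ of $B_K(y,r)$. Apply the Vitali covering lemma, for the norm $|\cdot|_K$, to those balls $B_K(y,r)$ which meet $[-R,R]^n$. It shows that the Lebesgue measure of $\wE\cap[-R,R]^n$ is at most $2\cdot5^nK^{n-1}$ times that of $E\cap[-R-2K,R+2K]^n$. Dividing by $R^n$ and letting $R\to\infty$ gives \eqref{e-meas}.

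We shall use the following observation.

\smallskip
$(*)$ \emph{Let $F$ be locally $C^{1,1}$ on $\wE$, with $|D^iF|\le B\delta^{2-i}$ for $i=0,1,2$. Then its extension by zero is in $C^{1,1}(\T^n)$, and $|D^iF|\ls B\one_{\{F\ne0\}}$ a.e. for $i=0,1,2$.}
\smallskip

Indeed, $\delta$ is $1$-Lipschitz and vanishes off $\wE$, so the extension is differentiable there with gradient zero. If a segment $[x,y]$ lies in $\wE$, the bound on $D^2F$ gives $|\nabla F(x)-\nabla F(y)|\ls B|x-y|$. Otherwise $\delta(x)+\delta(y)\le|x-y|$, and the bound on $\nabla F$ gives the same estimate. Finally, the first and second derivatives of a $C^{1,1}$ function vanish a.e. on its zero set.

\smallskip
{\bf Step II} (The spiral). Fix a continuous function $\omega:\R\to[0,1]$ which equals $1$ on $[0.4,1.1]$ and vanishes outside $[0.38,1.15]$. Fix a smooth $\rho\ge0$ with integral $1$, supported in $B(0,0.05)$. For $k\ge0$ put
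$$\rho_k(y):=2^{kn}K^{1-n}\rho(2^ky_1,2^ky'/K),\qquad\zeta_k:=\rho_k*\omega(2^k\delta).$$
On the support of $\rho_k$ we have $2^k|y|_K\le0.05$. Hence
$$\zeta_k=1\ \text{ on }\{0.45\le2^k\delta\le1.05\},\qquad{\rm supp}\,\zeta_k\subset\{0.33\le2^k\delta\le1.2\}.$$
In particular $\zeta_k$ and $\zeta_l$ have disjoint supports if $|k-l|\ge2$. For a multi-index $\gamma=(\gamma_1,\gamma')$ with $|\gamma|\le4$ we have $|\partial^\gamma\zeta_k|\ls2^{k|\gamma|}K^{-|\gamma'|}$. Define
$$\psi:=\Big(\sum_{k\ {\rm even}}4^{-k}\zeta_k\,e^{\ii2^kx_1},\ \sum_{k\ {\rm odd}}4^{-k}\zeta_k\,e^{\ii2^kx_1}\Big).$$
This map vanishes off $\wE$. On $\wE$ the sums are locally finite, and
\begin{equation}\label{e-der}
|\partial^\gamma\psi|\ls\delta^{2-|\gamma|}K^{-|\gamma'|}\quad(|\gamma|\le4),\qquad|\partial_1^2\psi|\ge1 .
\end{equation}
To see the lower bound at $x\in\wE$, choose $k\ge0$ with $\frac12<2^k\delta(x)\le1$. Near $x$, one component of $\psi$ equals $4^{-k}e^{\ii2^kx_1}$.

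By $(*)$, $\psi$ satisfies \eqref{e-size}. The right-hand side of \eqref{e-gauss} vanishes unless $i\ne j$ and $k\ne l$, and then at least two of the four indices differ from $1$. So \eqref{e-der} implies \eqref{e-psi}.

\smallskip
{\bf Step III} (The second factor). Put
$$\phi:=-\frac b2\,\frac{\partial_1^2\psi}{|\partial_1^2\psi|^2}\ \text{ on }\wE,\qquad\phi:=0\ \text{ elsewhere}.$$
By \eqref{e-b} and \eqref{e-der}, $|D^i\phi|\ls\delta^{2-i}$ on $\wE$ for $i\le2$. Since $\phi$ vanishes off $E$, $(*)$ gives \eqref{e-size} for $\phi$. By \eqref{e-parts}, the left-hand side of \eqref{e-mixed} is $|\cS\tau|$, where
$$\tau:=-2\phi\cdot D^2\psi-b\,\be_1\otimes\be_1 .$$
We have $\tau_{11}=0$. For $(j,l)\ne(1,1)$,
$$\tau_{jl}=b\,\frac{\partial_1^2\psi\cdot\partial_j\partial_l\psi}{|\partial_1^2\psi|^2}\quad\text{on }\wE ,$$
so \eqref{e-b} and \eqref{e-der} give $|D^i\tau_{jl}|\ls K^{-1}\delta^{2-i}$ for $i\le2$. Since $\tau$ vanishes off $E$, $(*)$ yields \eqref{e-mixed}.

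Finally, let $b_\nu\to b$ uniformly, with all these functions as in the statement. Then $\delta_\nu\to\delta$ uniformly, so for each $k$ the cutoffs $\zeta_k$ converge with all their derivatives. Hence $\psi_\nu\to\psi$ uniformly. If $b(x)=0$, then $|\phi_\nu(x)|\le|b_\nu(x)|\to0=\phi(x)$. If $b(x)\ne0$, then $\delta_\nu(x)$ stays away from $0$ for large $\nu$, only finitely many $k$ contribute at $x$, and again $\phi_\nu(x)\to\phi(x)$. The maps $\phi_\nu$ are uniformly Lipschitz, so the convergence is uniform.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t-fac}]
Write $h=\sum_{\xi\in\Xi}a_\xi\,\xi\otimes\xi$, where $\|a_\xi\|_X\ls1$. The operator $Q$ is quadratic, and it is additive for maps placed in orthogonal subspaces. It therefore suffices to treat $h=a\,\xi\otimes\xi$, for a fixed $\xi\in\Xi$ and $\|a\|_X\le1$, by a map with values in $\R^{32n}$.

\smallskip
{\bf Case (S).} After a change of variables in ${\rm GL}_n(\Z)$, under which $Q$ and $\cS$ transform as tensors, we may assume that $\xi=\be_1$. Let $\Lambda\ge4$ be a large number and put $K:=\Lambda^{2n}$. The implicit constants below do not depend on $\Lambda$. Define
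$$a_0:=T_1a,\qquad a_j:=T_{\Lambda^j}a-T_{\Lambda^{j-1}}a\quad(j\ge1),\qquad E_j:=\{a_j\ne0\}.$$
By Lemma \ref{l-trunc}, $\sum_ja_j=a$ uniformly, and $E_j\subset\{\Theta>\Lambda^{j-1}\}$ for $j\ge1$. Hence
\begin{equation}\label{e-levels}
\sum_{j\ge0}\Lambda^{jp}|E_j|\le|\T^n|+2\Lambda^p\|\Theta\|_p^p\ls\Lambda^p .
\end{equation}
By the same lemma and the embedding $X\subset C^0$, there is $C_0=C_0(n,p)$ such that each $b_j:=a_j/(C_0\Lambda^j)$ satisfies the assumptions of Lemma \ref{l-one}. Let $\wE_j,\psi_j,\phi_j$ be the objects which that lemma provides, and put
$$W:=\sum_j\Lambda^j\one_{E_j},\qquad\widetilde W:=\sum_j\Lambda^j\one_{\wE_j}.$$
Each sum is at most twice the supremum of its terms. Since $p>n/2$, we have $K^{(n-1)/p}\le\Lambda^{4n-4}$. Thus \eqref{e-levels} and \eqref{e-meas} give
\begin{equation}\label{e-W}
\|W\|_p\ls\Lambda,\qquad\|\widetilde W\|_p\ls\Lambda K^{(n-1)/p}\le\Lambda^{4n-3}.
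\end{equation}

Split $\R^{32n}$ into $8n$ orthogonal copies of $\C^2$, indexed by the residues modulo $8n$. Place the map
$$V_j:=(C_0\Lambda^j)^{1/2}\big(\Lambda\psi_j+\Lambda^{-1}\phi_j\big)$$
in the copy with index $j$, and set $V:=\sum_jV_j$. By \eqref{e-size},
\begin{equation}\label{e-Vj}
|D^iV_j|\ls\Lambda^{1+j/2}\one_{\wE_j}\qquad(i=0,1,2).
\end{equation}
Hence $\sum_j|D^iV_j|\ls\Lambda\widetilde W^{1/2}\in L^{2p}$. So the series converges in $Y$, and (a) holds with a constant depending on $\Lambda$.

To prove (b), we first consider the diagonal terms. We have
$$Q(V_j)-a_j\,\be_1\otimes\be_1=C_0\Lambda^j\Big[\Lambda^2Q(\psi_j)+\big(2Q(\phi_j,\psi_j)-b_j\,\be_1\otimes\be_1\big)+\Lambda^{-2}Q(\phi_j)\Big].$$
Apply \eqref{e-psi} to the first term, \eqref{e-mixed} to the second, and \eqref{e-point} with \eqref{e-size} to the third. This gives
$$|\cS(Q(V_j)-a_j\,\be_1\otimes\be_1)|\ls\Lambda^j\big(\Lambda^{2-4n}\one_{\wE_j}+\Lambda^{-2}\one_{E_j}\big).$$
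Next, if $i<j$, then $Q(V_i,V_j)=0$ unless $i\le j-8n$. By \eqref{e-point} and \eqref{e-Vj},
$$\sum_{i<j}|\cS Q(V_i,V_j)|\ls\Lambda^{2+j/2}\one_{\wE_j}\sum_{i\le j-8n}\Lambda^{i/2}\ls\Lambda^{j}\Lambda^{2-4n}\one_{\wE_j}.$$
We sum these estimates over $j\le J$ and let $J\to\infty$. The partial sums converge in distributions, so \eqref{e-W} yields
$$\|\cS(Q(V)-a\,\be_1\otimes\be_1)\|_p\ls\Lambda^{2-4n}\|\widetilde W\|_p+\Lambda^{-2}\|W\|_p\ls\Lambda^{-1}.$$
This is (b) when $\Lambda$ is large.

By Lemmas \ref{l-trunc} and \ref{l-one}, each $V_j$ depends continuously on $a$ for uniform convergence. By \eqref{e-Vj}, \eqref{e-meas} and \eqref{e-levels}, we have $\|V_j\|_{L^1}\le C(\Lambda)\Lambda^{j/2-jp}$ uniformly in $a$. Hence $V$ is continuous with values in $L^1$. Now (c) follows from (a) and Lemma \ref{l-Q}.

\smallskip
{\bf Case (H).} Here one spiral of Weierstrass type serves for all $a$, and the target is $\C^3$. Let $d$ be a large integer and $\Lambda:=2^{d(1-\alpha)}$. For $k\ge0$ put
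$$j(k):=\lfloor k/d\rfloor,\qquad\mu_k:=2^{dj(k)},\qquad\sigma_k(x):=e^{\ii\mu_k\xi\cdot x}\,\be_{j(k)},$$
where the basis vectors of $\C^3$ are indexed modulo $3$. Define
$$\psi_k:=\begin{cases}\mu_k^{-1-\alpha}\sigma_k&\text{if }d\text{ divides }k,\\0&\text{otherwise},\end{cases}\qquad\phi_k:=\tfrac12\mu_k^{\alpha-1}(P_ka)\,\sigma_k .$$
The sequence $(\psi_k)$ is $1$-admissible. The sequence $(\phi_k)$ is $\Lambda$-admissible, because $2^{k-d}\le\mu_k\le2^k$ and $\|P_ka\|_\infty\le2^{-2\alpha k}$. Let
$$\psi:=\sum_k\psi_k,\qquad\phi:=\sum_k\phi_k,\qquad V:=\Lambda^{5/4}\psi+\Lambda^{-5/4}\phi .$$
Then (a) holds. Property (c) holds because each $\phi_k$ depends continuously on $a$ and the series converges in $C^1$ uniformly in $a$.

The tensors $Q(\psi_k)$ are constant, and $Q(\psi_k,\psi_l)=0$ for $0<|k-l|<3d$. Hence Lemma \ref{l-gap} gives $\|\cS Q(\psi)\|_{X_-}\ls\Lambda^{-3}$. It also gives $\|\cS Q(\phi)\|_{X_-}\ls\Lambda^2$.

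If $d$ divides $k$ and $j(l)=j(k)$, then $2Q(\psi_k,\phi_l)=(P_la)\,\xi\otimes\xi$, since $P_la$ is real and $\ii\sigma_k\cdot\sigma_k=0$. These terms add up to $a\,\xi\otimes\xi$. Any other nonzero term $Q(\psi_k,\phi_l)$ has $|j(k)-j(l)|\ge3$, and so $|k-l|\ge2d$. Lemma \ref{l-gap} then gives
$$\|\cS(2Q(\psi,\phi)-a\,\xi\otimes\xi)\|_{X_-}\ls\Lambda\cdot\Lambda^{-2}.$$
Altogether,
$$\|\cS(Q(V)-a\,\xi\otimes\xi)\|_{X_-}\ls\Lambda^{5/2}\Lambda^{-3}+\Lambda^{-1}+\Lambda^{-5/2}\Lambda^2\ls\Lambda^{-1/2}.$$
This is (b) when $d$ is large, and the proof of Theorem \ref{t-fac} is complete.
\end{proof}

\section{The perturbation theorem on the torus}\label{s4}

We now remove the error in Theorem \ref{t-fac}. Recall Schauder's theorem: a continuous map of a nonempty compact convex subset of a Banach space into itself has a fixed point.

\begin{thm}\label{t-pert}
In both settings there is $\epsilon_0>0$, depending only on $n$ and on $p$ or $\alpha$, with the following property. If $\|f\|_\cE\le\epsilon_0$, then $Q(u)=Q(u_0)+f$ for some $u\in Y$ with values in $\R^{n(n+1)+N_1}$.
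\end{thm}

\begin{proof}
Let $C_1$ be as in Lemma \ref{l-dec}, and let $V$ be given by Theorem \ref{t-fac} with $\epsilon:=1/(2C_1)$. By (a), Lemma \ref{l-Q} and the embedding $X\subset Y_-$, there is a constant $C_2$ such that $\|Q(V(h))-h\|_{Y_-}\le C_2$ for all $h\in\mathcal B$. Let
$$\mathcal K:=\{(h,z):\ h\in\mathcal B,\ \|z\|_Y\le C_1C_2+1\},$$
where $z$ takes values in $\C^\Xi$. This is a compact convex subset of $C^0\times C^1$. By Lemma \ref{l-Q} we can fix $t>0$ such that $t\|Q(z)\|_\cE\le\epsilon/2$ on $\mathcal K$. Put $\epsilon_0:=t\epsilon/2$.

Given $f$ with $\|f\|_\cE\le\epsilon_0$, define for $(h,z)\in\mathcal K$
$$F(h,z):=t^{-1}f-tQ(z)-\big(Q(V(h))-h\big),\qquad\Psi(h,z):=\big(HF(h,z),\,ZF(h,z)\big).$$
By (b), $\|\cS F\|_{X_-}\le2\epsilon$, and we also have $\|F\|_{Y_-}\le\epsilon+C_2$. Lemma \ref{l-dec} gives $\|HF\|_X\le1$ and $\|ZF\|_Y\le C_1C_2+1$. Thus $\Psi(\mathcal K)\subset\mathcal K$.

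Let $(h_\nu,z_\nu)\to(h,z)$ in $\mathcal K$. By (c) and Lemma \ref{l-Q}, $F(h_\nu,z_\nu)\to F(h,z)$ uniformly. Hence $\Psi(h_\nu,z_\nu)\to\Psi(h,z)$ in distributions, and by the compactness of $\mathcal K$ also in $C^0\times C^1$. So $\Psi$ is continuous and has a fixed point $(h,z)$.

By Lemma \ref{l-dec}, the fixed point satisfies $h+2Q(u_0,z)=F(h,z)$, that is,
$$2Q(u_0,z)+tQ(z)+Q(V(h))=t^{-1}f .$$
The map $u:=(u_0+tz,\ t^{1/2}V(h))$ therefore satisfies $Q(u)=Q(u_0)+f$.
\end{proof}

We combine this with Nash's theorem \cite{n56}: every smooth metric on a closed $n$-manifold is induced by a smooth embedding into $\R^{n(3n+11)/2}$. Put
$$N_2:=n(n+1)+N_1+n(3n+11)/2 .$$

\begin{prop}\label{p-torus}
In both settings, every positive definite $g\in\cE$ on $\T^n$ equals $Q(u)$ for some $u:\T^n\to\R^{N_2}$ of class $Y$.
\end{prop}

\begin{proof}
Choose $c>0$ such that $g-c^2Q(u_0)$ is positive definite.

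In setting (S), the mollifications of $g$ converge to $g$ in $\cE$ and uniformly. So there is a smooth $g_1$ such that $\|g-g_1\|_\cE\le c^2\epsilon_0$ and $g_1-c^2Q(u_0)$ is positive definite. Write
\begin{equation}\label{e-split}
g=c^2\big[Q(u_0)+c^{-2}(g-g_1)\big]+\big[g_1-c^2Q(u_0)\big].
\end{equation}
Apply Theorem \ref{t-pert} to the first bracket and Nash's theorem to the second, and place the two maps in orthogonal subspaces.

In setting (H) smooth tensors are not dense, so we first dilate. Let $m=2^\nu$ and write $F^m:=F(\cdot/m)$. For $k\ge1$ we have $P_k(F^m)=(P_{k+\nu}F)^m$. Hence, for every real $s$,
$$\|F^m-P_0F^m\|_{C^s_*}\le C(n,s)\,m^{-s}\|F\|_{C^s_*}.$$
Since $\cS(g^m)=m^{-2}(\cS g)^m$, the smooth tensor $g_1:=P_0g^m$ satisfies
$$\|g^m-g_1\|_\cE\ls(m^{-\alpha}+m^{-2\alpha})\|g\|_\cE .$$
The number $\epsilon_0$ does not depend on $m$, and $Q(u_0)$ is constant. For large $m$ we can therefore use \eqref{e-split} with $g^m$ in place of $g$. We obtain a $2\pi m\Z^n$-periodic $v\in Y$ with $Q(v)=g^m$, and take $u(x):=m^{-1}v(mx)$.
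\end{proof}

\section{The proof of Theorems \ref{t-sob} and \ref{t-hol}}\label{s5}

We prove the two theorems together, using setting (S) with $p=q/2$ for the first and setting (H) for the second. In either case the condition on $g$ says that, locally in every chart,
\begin{equation}\label{e-cond}
g\in Y_-\quad\text{and}\quad\cS g\in X_- .
\end{equation}

\begin{proof}[\bf Proof of Theorems \ref{t-sob} and \ref{t-hol}]
{\bf Sufficiency:} Assume \eqref{e-cond}. Choose a locally finite cover $\{U_\nu\}_{\nu\ge1}$ of $M$ by relatively compact chart domains which splits into $n+1$ families $\mathcal F_0,\dots,\mathcal F_n$, each consisting of pairwise disjoint sets. For example, take a fine triangulation and let $\mathcal F_i$ consist of the open stars, in its barycentric subdivision, of the barycenters of the $i$-simplices. We identify each $U_\nu$ with an open subset of $(-1,1)^n\subset\T^n$. Choose $\chi_\nu\in C_c^\infty(U_\nu)$ with $\sum_\nu\chi_\nu^2=1$.

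By Whitney's theorem there is a smooth embedding $\iota_0$ of $M$ into the unit sphere of $\R^{2n+2}$. Choose $s_\nu>0$ so small that the differential of $s_\nu\chi_\nu^2\iota_0$ has operator norm at most $2^{-\nu-1}$ with respect to $g$. Put $\iota:=\sum_\nu s_\nu\chi_\nu^2\iota_0$. Then $Q(\iota)\le g/4$, and $\iota$ is an embedding because $\iota/|\iota|=\iota_0$. Next choose $r_\nu>0$ with $r_\nu^2Q(\chi_\nu)\le2^{-\nu-2}g$. The tensor
$$\tilde g:=g-Q(\iota)-\sum_\nu r_\nu^2Q(\chi_\nu)$$
satisfies $\tilde g\ge g/2$. It differs from $g$ by a smooth tensor, so it satisfies \eqref{e-cond}.

Let $\theta_\nu\in C_c^\infty(U_\nu)$ take values in $[0,1]$ and equal $1$ on ${\rm supp}\,\chi_\nu$. Then $g_\nu:=\theta_\nu\tilde g+(1-\theta_\nu)I$ is a metric on $\T^n$. The difference $\cS(\theta_\nu\tilde g)-\theta_\nu\cS\tilde g$ involves at most one derivative of $\tilde g$, and so it lies in $X_-$. Hence $g_\nu\in\cE$. Proposition \ref{p-torus} gives a map $v_\nu=(v_\nu^1,\dots,v_\nu^{N_2})\in Y$ with $Q(v_\nu)=g_\nu$. Put
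$$w_\nu:=\frac{r_\nu}{\sqrt{N_2}}\Big(\exp\big(\ii\sqrt{N_2}\,v_\nu^k/r_\nu\big)\Big)_{k=1}^{N_2}.$$
By the chain rule, $w_\nu\in Y$ and $Q(w_\nu)=g_\nu$. Since $|w_\nu|=r_\nu$ is constant, $w_\nu$ is orthogonal to its derivatives. Therefore
$$Q(\chi_\nu w_\nu)=\chi_\nu^2\,\tilde g+r_\nu^2Q(\chi_\nu).$$
Finally, define
$$u:=\Big(\iota,\ \sum_{U_\nu\in\mathcal F_0}\chi_\nu w_\nu,\ \dots,\ \sum_{U_\nu\in\mathcal F_n}\chi_\nu w_\nu\Big),$$
which takes values in $\R^N$ with $N:=2(n+1)(N_2+1)$. This map is locally of class $Y$. It is an embedding because $\iota$ is one. The terms in each sum have disjoint supports, so
$$Q(u)=Q(\iota)+\tilde g+\sum_\nu r_\nu^2Q(\chi_\nu)=g .$$

{\bf Necessity:} Let $g=Q(u)$, where $u$ is locally of class $Y$ and takes values in any Euclidean space. Fix a chart and a point in it. Multiplying $u$ by a cutoff function, we obtain a periodic map $v\in Y$ with $Q(v)=g$ near that point. By Lemma \ref{l-Q}, $Q(v)\in\cE$, which gives \eqref{e-cond}.
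\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c-main}]
Take $\alpha=\beta/2$ in (i) and $q=2p$ in (ii). In both cases $g$ is locally in $X$. Since $X\subset Y_-$ and $\cS$ maps $X$ to $X_-$, condition \eqref{e-cond} holds, and the embedding exists.

For the last assertion, consider a metric which in some chart has the form $I+f(x_1)\,\be_2\otimes\be_2$ with $|f|<1$. Then $(\cS g)_{1212}=-f''$. By the necessity part, an isometric embedding of class $C^{1,\alpha}_\loc$ with $\alpha<1$ forces $f\in C^{2\alpha}_{*,\loc}$, and one of class $W^{2,q}_\loc$ forces $f\in W^{2,q/2}_\loc$. It suffices to choose $f\in C^\beta_*$ which is locally in no $C^{\beta'}_*$ with $\beta'>\beta$, or $f\in W^{2,p}$ which is locally in no $W^{2,p'}$ with $p'>p$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{bcd} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

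\bibitem{bn} V. N. Berestovskij and I. G. Nikolaev, Multidimensional generalized Riemannian spaces, in \emph{Geometry IV}, Encyclopaedia Math. Sci. 70, Springer, 1993.

\bibitem{be} P. Bernard, Lasry--Lions regularization and a lemma of Ilmanen, Rend. Semin. Mat. Univ. Padova 124 (2010).

\bibitem{cz} A. P. Calder\'on and A. Zygmund, Local properties of solutions of elliptic partial differential equations, Studia Math. 20 (1961).

\bibitem{cl} G.-Q. G. Chen and S. Li, Compensated compactness in Banach spaces and weak rigidity of isometric immersions of manifolds, arXiv:1610.01649.

\bibitem{ch} H. Cheng, Bounded curvature manifolds without Euclidean isometric immersions of bounded mean curvature, arXiv:2609.19168.

\bibitem{clms} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, Compensated compactness and Hardy spaces, J. Math. Pures Appl. 72 (1993).

\bibitem{cds} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, arXiv:0905.0370.

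\bibitem{dlmwy} X. T. Duong, J. Li, S. Mao, H. Wu and D. Yang, Compactness of Riesz transform commutator associated with Bessel operators, J. Anal. Math. 135 (2018).

\bibitem{g} M. G\"unther, On the perturbation problem associated to isometric embeddings of Riemannian manifolds, Ann. Global Anal. Geom. 7 (1989).

\bibitem{ho} L. H\"ormander, On the Nash--Moser implicit function theorem, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985).

\bibitem{hy} T. P. Hyt\"onen, The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator, arXiv:1804.11167.

\bibitem{j} H. Jacobowitz, Implicit function theorems and isometric embeddings, Ann. of Math. 95 (1972).

\bibitem{k} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, Ark. Mat. 16 (1978).

\bibitem{kl} V. Kapovitch and A. Lytchak, Remarks on manifolds with two sided curvature bounds, arXiv:2101.03050.

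\bibitem{le} M. Lewicka, Full flexibility of isometric immersions of metrics with low H\"older regularity in Poznyak theorem's dimension, arXiv:2511.16305.

\bibitem{li} S. Li, Existence of semiglobal $W^{2,p}$-isometric immersions for negatively curved surface metrics with unbounded second fundamental form, arXiv:2607.18792.

\bibitem{lin} S. Lindberg, A note on the Jacobian problem of Coifman, Lions, Meyer and Semmes, arXiv:2208.13576.

\bibitem{n54} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).

\bibitem{n56} J. Nash, The imbedding problem for Riemannian manifolds, Ann. of Math. 63 (1956).

\bibitem{nn} I. Newell and L. Nguyen, Cartan's and Gauss's equations and rigidity theorems for isometric embeddings in low Sobolev regularity, arXiv:2607.02412.

\bibitem{u78} A. Uchiyama, On the compactness of operators of Hankel type, T\^ohoku Math. J. 30 (1978).

\bibitem{u81} A. Uchiyama, The factorization of $H^p$ on the space of homogeneous type, Pacific J. Math. 92 (1981).

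\bibitem{z} K. Zhang, Compensated convexity and its applications, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\end{thebibliography}

\end{document}
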